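\documentclass[12pt]{amsart}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bp}{{\bf p}}
\newcommand{\br}{{\bf r}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\pf}{\noindent {\bf Proof:} \ }
\newcommand{\epf}{\hfill $\square$ \medskip}

\title{On the ergodicity of a quadratic Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the vector field $(-3xy+\ve z,\ 4x^2+y^2-1,\ yz-\ve x)$, a
steady Stokes flow in the unit ball that is integrable at $\ve=0$.
For every sufficiently small $\ve\neq0$ we prove that (a) its
streamlines are coded one-to-one by binary sequences, so that its
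heteroclinic tangle is a single horseshoe filling the ball; (b) every
closed streamline is hyperbolic, and almost every streamline has a
positive Lyapunov exponent; and (c) the flow is ergodic with respect
to volume. In particular, a steady Stokes flow, and a quadratic
divergence-free vector field on ${\mathbb R}^3$, can have positive
metric entropy.
\end{abstract}

\maketitle

\section{Introduction}

A slow, steady viscous flow in a closed container can have chaotic
streamlines. Computations going back to Bajer and Moffatt \cite{BM}
suggest much more: in some flows a single streamline appears to fill
the container. It has been an open problem to prove, for any steady
Stokes flow, that the chaotic streamlines occupy a positive volume.
We solve this problem by showing that the flow of
\begin{equation}\label{eq}
\dot x=-3xy+\ve z,\qquad \dot y=4x^2+y^2-1,\qquad \dot z=yz-\ve x
\end{equation}
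is ergodic and hyperbolic in the unit ball $B$.

\smallskip

\noindent {\bf A. Description of results.} \ At $\ve=0$ the disc
$x=0$ divides $B$ into two cells, each filled with closed streamlines
around a line of equilibria. This disc and the two meridians in the
plane $z=0$ form a heteroclinic cycle between the poles $(0,\pm1,0)$.
The terms in $\ve$ add a slow rigid rotation about the $y$-axis,
which breaks the cycle. A streamline now descends through the middle
of the ball and climbs back through one cell or the other. We record
$+1$ or $-1$ for each climb.

For all sufficiently small $\ve\ne0$ we prove the following.

(a) The return map to a section through the middle of the ball is
topologically conjugate to the baker's map. Every two-sided sequence
with infinitely many changes of sign in both directions is recorded
by exactly one streamline.

(b) There are no elliptic closed streamlines, and the Lyapunov
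exponents are nonzero transversally to the flow at almost every
point.

(c) The flow is ergodic. Thus almost every streamline is uniformly
distributed in $B$, although the flow is arbitrarily close to an
integrable one.

These are Theorems \ref{th1}--\ref{th3} of Section \ref{s4}.

\smallskip

\noindent {\bf B. Method of study.} \ The idea is taken from the work
of Wang and Oksasoglu \cite{WO} on periodically forced homoclinic
loops. They set aside the picture of the tangled invariant manifolds
and compute a return map around the loop, piece by piece. This map is
singular on the stable manifold of the saddle. The singularity
supplies expansion, and the only obstacle to invariant cones is a
fold. When the fold is thrown out through an escape window, the
\emph{entire} tangle is one horseshoe of infinitely many symbols.

We carry this over to a flow from which nothing escapes, so that the
entire tangle has full volume. There is then no window for a fold,
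and we need a return map with no fold at all. Near the cycle, in the
variables $(q,P)$ of Sect. \ref{s2.2}, the return map of (\ref{eq})
is roughly the composition of
\[
P\mapsto P-{\rm const}\cdot\ve\,{\rm sgn}(q)|q|^{-1/3}
\qquad\text{and}\qquad
q\mapsto q+\tfrac43\ve P(1+P^2)^{-2}.
\]
The singular term is monotone on each side of $q=0$. Away from the
cycle it continues as the derivative of a convex function. Using
these two facts we construct invariant cones on the whole section,
with separate arguments near the singularity and away from it, as in
\cite{WO}.

The canonical forms are set up in Section \ref{s2}. The return map
and its cones are obtained in Section \ref{s3}, and the theorems are
stated and proved in Section \ref{s4}. The Appendix proves the
convexity just mentioned.

\smallskip

\noindent {\bf C. Remarks on history.} \ The study of stirring by
chaotic advection began with Aref \cite{A}. Bajer and Moffatt
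\cite{BM} described the quadratic Stokes flows in a ball, and Stone,
Nadim and Strogatz \cite{SNS} studied cubic ones. Both (\ref{eq}) and
the stretch--twist--fold flow of \cite{BM}, with its second parameter
set to zero, belong to the family
\begin{equation}\label{fam}
\big(-(2+\gamma)xy+\ve z,\ \ (3+\gamma)x^2+y^2+(1-\gamma)z^2-1,\ \
\gamma yz-\ve x\big).
\end{equation}
Ours is $\gamma=1$, and theirs is $\gamma=2/3$ up to a change of time
scale.

The works closest to ours are those of Vainshtein, Vasiliev and
Neishtadt \cite{VVN} and of Neishtadt, Sim\'o and Vasiliev
\cite{NSV}. They explain the wandering of streamlines for
$\gamma=2/3$ by jumps of an adiabatic invariant at the separatrix,
and they study the statistics of these jumps asymptotically and
numerically. The mechanism behind our singular term is theirs.

For a fixed flow, Melnikov's method yields horseshoes of zero volume.
Chaos on a positive volume is known for systems built for the purpose:
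linked twist maps \cite{SOW}, the flows of Hu, Pesin and Talitskaya
\cite{HPT} and of MacKay \cite{M}, and the smooth near-integrable maps
of Berger and Turaev \cite{BT}. We know of no earlier proof of
positive metric entropy for a steady Stokes flow, or for a quadratic
divergence-free field on ${\mathbb R}^3$.

We also use Wojtkowski's cone method \cite{W}, Pesin's theory
\cite{P}, \cite{BP}, and Hopf's argument. Our coding, and our rescaled
coordinates on the section, are modelled on those introduced by
Gutzwiller \cite{G} for the anisotropic Kepler problem.

\section{Equations and Canonical Forms}\label{s2}

\subsection{Equations of study}\label{s2.1}
Let $u$ be the vector field (\ref{eq}). Then
\[
{\rm div}\,u=0,\qquad \Delta u=\nabla(10y),\qquad
u\cdot(x,y,z)=y\,(x^2+y^2+z^2-1).
\]
So $u$ solves the Stokes equations and is tangent to the unit sphere.
Changing the sign of $z$ if necessary, we take $\ve>0$. The map
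$\cS(x,y,z)=(-x,y,-z)$ preserves the flow, and
$\cR(x,y,z)=(x,-y,-z)$ reverses it.

For small $\ve$ both poles are hyperbolic saddles. The south pole
$(0,-1,0)$ has a two-dimensional stable manifold. The north pole has
a one-dimensional stable manifold, contained in the sphere. The two
chords
\[
\ell_\pm=\{x=\pm x_\ve,\ 3xy=\ve z\},\qquad
x_\ve=\sqrt{\tfrac14-\tfrac1{12}\ve^2},
\]
are invariant, because $\dot x=0$ and $3x\dot y=\ve\dot z$ on them.

In the open ball $B$ put
\[
\rho=\sqrt{1-x^2-y^2},\qquad \omega=z/\rho=\tanh s,\qquad X=x\rho^3 .
\]
Then
\begin{equation}\label{slow}
\dot X=\ve\omega\rho^2(\rho^2-3x^2),\qquad \dot s=-\ve x/\rho .
\end{equation}
The function $X(x,y)$ has a nondegenerate maximum $X_m=3\sqrt3/16$ at
$(\frac12,0)$. At $\ve=0$ the streamlines with $0<|X|<X_m$ are closed,
and $\{X=0\}$ is the heteroclinic cycle.

\smallskip

\noindent {\bf Small scales and notation:} \ We choose constants
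$1\gg\eta\gg\sigma\gg\delta\gg\ve$ in this order, each small in terms
of the preceding ones. The letter $K$ and the symbol $O(\cdot)$ denote
bounds independent of the point and of $\sigma,\delta,\ve$. Dependence
on $\sigma$ or $\delta$ is shown by a subscript.

\subsection{A canonical form around the heteroclinic cycle}\label{s2.2}
Put
\[
Y=(1-x^2-y^2-z^2)^{-1/2},\quad q=xY^{-3},\quad P=zY,\quad V=yY,\quad
\kappa=1+P^2 .
\]
Then $P=\sinh s$, $\omega=P/\sqrt\kappa$ and $X=q\kappa^{3/2}$.
Equation (\ref{eq}) becomes
\begin{equation}\label{can}
\begin{gathered}
\dot q=\ve PY^{-4},\quad \dot P=-\ve qY^4,\quad \dot Y=-V,\quad
\dot V=(4x^2-1)Y,\\
x=qY^3,\qquad Y^2(1-x^2)=\kappa+V^2 .
\end{gathered}
\end{equation}
Where $|x|\le\frac14$, the second line determines $Y$ as a function of
$(q,P,V)$, and $V$ decreases. With $'=-d/dV$ and $H=-\frac13Y^{-3}$ we
obtain the Hamiltonian system
\begin{equation}\label{ham}
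q'=\ve H_P=\frac{\ve PY^{-5}}{1-4x^2},\qquad
P'=-\ve H_q=-\frac{\ve x}{1-4x^2}.
\end{equation}
Here we used $Y_q=xY^4/(1-4x^2)$ and $Y_P=PY^{-1}/(1-4x^2)$.
Differentiating once more, and using $|P|\le Y$, we find
\begin{equation}\label{hess}
\begin{gathered}
H_{qq}=Y^3(1+O(x^2)),\qquad H_{qP}=O(|x|/Y),\\
H_{PP}=Y^{-5}\big(1-5P^2Y^{-2}+O(x^2)\big).
\end{gathered}
\end{equation}

\subsection{A canonical form around the chords}\label{s2.3}
In the variables $(x,y,\omega)$ the flow is smooth up to
$\omega=\pm1$ wherever $\rho>0$. The chord $\ell_+$ is given by
$x=x_\ve$, $y=y_\ve(\omega)$, with $y_\ve=O(\ve)$ smooth and odd.

Fix a bump function $\chi(x,y)$ that is even in $y$, equals $1$ near
$(\frac12,0)$, and is supported in $\{X>\frac12X_m\}$. Put
\[
(\tilde x,\tilde y)=(x,y)-\chi(x,y)\,\big(x_\ve-\tfrac12,\ y_\ve(\omega)\big)
\]
for $x\ge0$, and extend this to $x<0$ by $\cS$. This change of
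variables commutes with $\cR$, and it moves the chords to
$(\pm\frac12,0)$.

From now on $X$ denotes the function $x\rho^3$ evaluated at
$(\tilde x,\tilde y)$. Nothing is changed where $|X|$ is small, and on
$\{\tilde y=0\}$ the change in $X$ is $O(\ve^2)$. We write
\[
a=\sqrt{X_m-|X|},\qquad A=\sqrt{X_m}.
\]

On $\{X\ge\delta/2\}$ let $\psi$ be the angle that is proportional to
time along the unperturbed closed curves, with $\psi=0$ on
$\{\tilde y=0,\ \tilde x>\frac12\}$. By reversibility, $\psi=\pi$ on
$\{\tilde y=0,\ \tilde x<\frac12\}$. Since $(\frac12,0)$ is a
nondegenerate center, $(a,\psi)$ are smooth polar coordinates on its
blow-up. The chord is invariant, so the equations take the form
\begin{equation}\label{polar}
\dot a=\ve a\,w_1,\qquad \dot\psi=w_2>0,\qquad \dot s=\ve w_3 .
\end{equation}
The $w_i$ are smooth functions of $(a,\psi,\omega,\ve)$, up to and
including $a=0$ and $\omega=\pm1$.

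\subsection{Technical estimates}\label{s2.4}
For $0<X<X_m$, integrate along the half $y>0$ of the unperturbed
closed curve and define
\[
F(X)=\int y^2\rho^2\,dt,\qquad m(X)=\int\frac x\rho\,dt .
\]
At $\ve=0$ we have $\dot\rho=y\rho$ and $\dot y=3x^2-\rho^2$. The
integral of $\frac{d}{dt}(y\rho^2)$ vanishes, and therefore
\begin{equation}\label{twoF}
\int\rho^2(\rho^2-3x^2)\,dt=2F .
\end{equation}

\begin{lemma}\label{convex}
We have $F'=-m$ and $F(X_m)=0$. On $(0,X_m]$, both $m$ and $F''$ are
continuous and positive, and $Xm$ and $X^2F''$ are bounded.
\end{lemma}

The proof is in the Appendix. Put $h=F/a^2$, and regard $h$ and $m$ as
functions of $a\in[0,A)$. Since $X=(A-a)(A+a)$ and $F$ is convex,
Lemma \ref{convex} gives
\begin{equation}\label{hm}
\begin{gathered}
h,\ m\ge m(X_m)>0,\qquad h_a\ge0,\qquad m_a=2aF''\ge0,\\
(A-a)\,m\le K,\qquad (A-a)^2m_a\le K .
\end{gathered}
\end{equation}

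\section{Derivation of Return Maps}\label{s3}

\subsection{Poincar\'e sections}
Inside $B$ let
\[
\cA=\{\tilde y=0,\ |\tilde x|<\tfrac12\},\qquad
\Sigma_\pm=\{\tilde y=0,\ \pm\tilde x>\tfrac12\},\qquad
\Sigma=\Sigma_+\cup\Sigma_- .
\]
We use $(X,s)$ as coordinates. Then $\cA=\{|X|<X_m\}$ and
$\Sigma_\pm=\{0<\pm X<X_m\}$, with $s\in{\mathbb R}$. In these
coordinates $\cR(X,s)=(X,-s)$ and $\cS(X,s)=(-X,-s)$.

The flow crosses $\cA$ downward and $\Sigma$ upward. This follows from
(\ref{polar}) where $|X|\ge\delta$, and from $\dot y=4x^2-1$
elsewhere.

\begin{lemma}\label{miss}
Every orbit in $B\setminus(\ell_+\cup\ell_-)$ meets $\cA\cup\Sigma$.
If its forward half from some time on does not, then this half stays
in $\{|X|<2\delta\}$ and tends to the south pole.
\end{lemma}
\pf By (\ref{polar}), an orbit through a point with $|X|\ge2\delta$
meets the sections both earlier and later. So a half-orbit that misses
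them stays in one of the compact sets
$N_\pm=\{|X|\le2\delta,\ \pm y\ge0\}\subset\overline B$.

If $\ve=\delta=0$, the only complete orbit in $N_\pm$ is a pole,
because $\dot y=y^2-1$ on the disc and $\dot y=3x^2$ on the meridians.
For small $\ve$ and $\delta$ the maximal invariant set of $N_\pm$ is
therefore close to the pole. By hyperbolicity it equals the pole.
Finally, no orbit in $B$ tends to the north pole in forward time. \epf

\subsection{Coordinates and cones on the sections}
Fix a smooth function $b(a)$ with $b'=1$ for $a\le A/3$ and $b=0$ for
$a\ge2A/3$. On the sections define the $C^1$ functions
\[
Z=\frac{X}{a(A+a)}\,\kappa^{\eta A/2},\qquad S=P\,e^{\eta b(a)} .
\]
We need their differentials in two forms.

For $X>0$ put $\alpha=-da/a$ and $\beta=ds$. Up to positive factors,
\begin{equation}\label{form1}
\begin{aligned}
dZ&=\alpha+\tau\beta, & \tau&=\eta(A-a)\omega,\\
dS&=\beta-\nu\alpha, & \nu&=\eta\,ab'(a)\,\omega .
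\end{aligned}
\end{equation}
For $|X|\le2\delta$, again up to positive factors,
\begin{equation}\label{form2}
dZ=dq+\Lambda\frac{qP}\kappa\,dP,\qquad dS=dP,\qquad
\Lambda=3+\frac{2\eta a^2}{A+a}\in\Big[3+\frac\eta2,\ 4\Big].
\end{equation}

Since $1+\tau\nu>0$, the two differentials are independent. Along each
level curve of $S$ in $\cA$, the function $Z$ increases from $-\infty$
to $\infty$. So $(Z,S)$ is a $C^1$ diffeomorphism from $\cA$ onto
${\mathbb R}^2$.

We describe tangent vectors by the pair $(dZ,dS)$, except on the part
of $\Sigma$ where $|X|<\ve^2$. There we use $(dq,dP)$, which amounts
to setting $\Lambda=0$. In either case the reversal $\cR$ has matrix
${\rm diag}(1,-1)$, and $\cS$ has matrix $-I$. We call a derivative
\emph{positive} if its matrix has positive entries and positive
determinant.

\subsection{The return map}
Let $G:\Sigma\to\cA$ be the map induced by the flow. We mark initial
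values by the subscript $0$ and final values by $*$. By the symmetry
$\cS$ it suffices to study $G$ on $\Sigma_+$.

\medskip

\noindent {\bf A. The map $G$ away from the cycle.}

\begin{prop}\label{far}
For $X_0\ge\delta$, the map $G$ is defined, $DG$ is positive, and
\begin{equation}\label{farest}
\ln a_*=\ln a_0-\ve\big(\omega_0h+O_\delta(\ve)\big),\qquad
s_*=s_0-\ve\big(m+O_\delta(\ve)\big).
\end{equation}
\end{prop}
\pf We drop the subscript $0$. By (\ref{polar}),
\[
\ln a_*=\ln a-\ve f(a,\omega,\ve),\qquad s_*=s-\ve g(a,\omega,\ve),
\]
with $f$ and $g$ smooth on a compact set that includes $a=0$ and
$\omega=\pm1$. By (\ref{slow}) and (\ref{twoF}), $f=\omega h$ and
$g=m$ at $\ve=0$. This is (\ref{farest}). Since
$d\omega=(1-\omega^2)\beta$,
\begin{align*}
\alpha_*&=\alpha+\ve\big(-af_a\alpha+(1-\omega^2)f_\omega\beta\big),\\
\beta_*&=\beta+\ve\big(ag_a\alpha-(1-\omega^2)g_\omega\beta\big).
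\end{align*}
We also have
\[
a_*-a=-\ve a(\omega h+O_\delta(\ve)),\qquad
\omega_*-\omega=-\ve(1-\omega^2)(m+O_\delta(\ve)).
\]
The determinant and the diagonal entries are positive because
$(\alpha_*,\beta_*)$ is close to $(\alpha,\beta)$. We compute the other
two entries from (\ref{form1}).

Take $(\alpha,\beta)=(-\tau,1)$. Each term of $\alpha_*+\tau_*\beta_*$
contains a factor $a$ or a factor $1-\omega^2$, and
\begin{align*}
\ve^{-1}(\alpha_*+\tau_*\beta_*)={}&(1-\omega^2)\big[h-\eta(A-a)m\big]\\
&+\eta a\omega^2\big[h+(A-a)h_a-\eta(A-a)^2m_a\big]\\
&+O_\delta\big(\ve(1-\omega^2+a)\big).
\end{align*}
By (\ref{hm}), both brackets exceed $\frac12m(X_m)$ when $\eta$ is
small. So this entry is positive.

Take $(\alpha,\beta)=(1,\nu)$. Each term of $\beta_*-\nu_*\alpha_*$
contains a factor $a$, and
\begin{align*}
(\ve a)^{-1}(\beta_*-\nu_*\alpha_*)=m_a
&+\eta\big[(ab')'\omega^2h+b'(1-\omega^2)m+ab'\omega^2h_a\big]\\
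&-\eta^2a\,b'^2\omega^2(1-\omega^2)h+O_\delta(\ve).
\end{align*}
There are three ranges. For $a\le A/3$ the right side is at least
$\frac12\eta\,m(X_m)+O_\delta(\ve)$. For $A/3\le a\le2A/3$ we have
$m_a\ge1/K$, which dominates when $\eta$ is small. For $a\ge2A/3$ the
right side is $m_a+O_\delta(\ve)$, and $m_a$ has a positive minimum on
$\{X\geq\delta\}$ in this range. So this entry is positive too. The
choice of $\eta$ did not depend on $\delta$. \epf

\noindent {\bf B. The map $G$ near the cycle.}

\begin{prop}\label{near}
For $0<X_0\le\delta$, the map $G$ is defined and $DG$ is positive.
With $\lambda=q_0^{1/3}$ we have
\begin{equation}\label{nearest}
\frac\ve{4\lambda}\le P_0-P_*\le\frac\ve\lambda,\qquad
\big|X_*-X_0-\tfrac23\ve\omega_*\big|\le\frac\ve{10}.
\end{equation}
\end{prop}
\pf Put $k=X_0^{1/3}=\lambda\sqrt{\kappa_0}$. We follow the orbit along
the meridian, and then past the north pole and down the disc. Values
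at the point where the two pieces meet carry the subscript $1$.

\smallskip

\noindent {\it Step 1. Along the meridian.} \ Treat $\lambda$ as a
constant and rescale:
\[
\bar q=q/\lambda^3,\qquad (\bar Y,\bar V,\bar P)=\lambda\,(Y,V,P).
\]
The equations (\ref{can}) keep their form, except that $\kappa$ is
replaced by $e+\bar P^2$, where $e=\lambda^2$. We regard $e$ as an
independent parameter. Our orbit starts with $\bar q=1$, $\bar V=0$
and $e+\bar P_0^2=k^2$.

For $\ve=e=\bar P=0$ and $\bar q$ near $1$, the solution starting from
$\bar V=0$ is
\[
x=\sech3t,\qquad \bar Y=(x/\bar q)^{1/3},\qquad \bar V=\bar Y\tanh3t .
\]
Let $t_1$ be the time at which $\bar V$ decreases through $\sigma$.
Then $x(t_1)=O(\sigma^3)$, and $t_1$ is a decreasing function of
$\bar q$.

For $(\bar q,\bar P,e,\ve)$ near $(1,0,0,0)$, the transition to this
crossing of $\bar V=\sigma$ is a smooth map
\[
(\bar q,\bar P)\mapsto(\bar q+\ve f,\ \bar P-\ve g).
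\]
At $\ve=0$ we have $f=\bar P\int_0^{t_1}\bar Y^{-4}dt$. If also
$e=\bar P=0$, then
\[
g=\bar q^{\,-1/3}\int_0^{t_1}\sech^{4/3}3t\,dt .
\]
The integral lies between $\frac13\tanh3t_1$ and $\pi/6$, and it
decreases with $\bar q$. So for small $\delta$ and $\ve$, at our
initial point,
\begin{equation}\label{fg}
f_{\bar P}>0,\qquad 0.3<g<0.6,\qquad -g_{\bar q}>0.1 .
\end{equation}
The functions $f,g$ and their first derivatives are $O_\sigma(1)$. At
the end of this step $V_1=\sigma/\lambda$ and $x_1=O(\sigma^3)$.

\smallskip

\noindent {\it Step 2. Down the disc.} \ We now use (\ref{ham}).
Suppose that $|x|\le\frac14$ for $V\in[\hat V,V_1]$, where
$\hat V\ge0$, and mark values at $\hat V$ by a hat. On this interval
$|P'|\le\ve$. Hence $|P-\hat P|\le\ve V$, and $Y^2$ is comparable to
$\hat\kappa+V^2$. It follows that
\[
|\hat q-q_1|\le K\ve\int_{\hat V}^\infty(\hat\kappa+V^2)^{-2}dV
\le K\ve\hat Y^{-3},\qquad \hat Y\le KY_1 .
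\]
Thus $|\hat x|\le K(\sigma^3+\ve)\le\sigma$. By continuity the orbit
stays in $|x|\le\sigma$ until it reaches $\cA$ at $V=0$. Taking
$\hat V=0$, we have on all of $[0,V_1]$
\begin{equation}\label{outer}
|x|\le\sigma,\qquad |P-P_*|\le\ve V,\qquad
Y^2=(\kappa_*+V^2)(1+O(\sigma)).
\end{equation}

In particular $\lambda|P_1-P_*|\le\ve\sigma$. Together with (\ref{fg})
this gives the first estimate in (\ref{nearest}). That estimate
implies
\begin{equation}\label{kk}
|\lambda\sqrt{\kappa_*}-k|\le\ve,\qquad\text{and so}\qquad
V_1\ge\sqrt{\kappa_*}/\sigma .
\end{equation}
The integrals of $(1+v^2)^{-5/2}$ and $(1+v^2)^{-7/2}$ over
$(0,\infty)$ are $\frac23$ and $\frac8{15}$. Substituting
$V=v\sqrt{\kappa_*}$, we obtain from (\ref{outer}) and (\ref{kk})
\begin{gather}
q_*-q_1=\ve\kappa_*^{-3/2}\big(\tfrac23\omega_*+O(\sigma)\big),
\label{drift}\\
\int_0^{V_1}Y^{-5}\big(1-5P^2Y^{-2}+O(\sigma)\big)dV
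=\kappa_*^{-2}\big(\tfrac23-\tfrac83\omega_*^2+O(\sigma)\big).
\label{twist}
\end{gather}
By (\ref{kk}),
$\kappa_*^{3/2}q_1=(\lambda\sqrt{\kappa_*})^3\bar q_1
=X_0+O_\sigma(\ve(k+\ve)^2)$. With (\ref{drift}) this gives the second
estimate in (\ref{nearest}).

\smallskip

\noindent {\it Step 3. The slopes stay finite.} \ For a tangent vector
write $r=dq/dP$ and $\bar r=r/\lambda^4=d\bar q/d\bar P$. The two edges
of the cone at the initial point are
\[
e_1:\ (dq,dP)=(1,0),\qquad
e_2:\ dP=1,\quad \bar r_0=-\Lambda_0\bar P_0/k^2 .
\]
Recall that $\Lambda_0=0$ if $X_0<\ve^2$. Otherwise $k\ge\ve^{2/3}$,
and $|\bar r_0|\le4/k$.

Apply the derivative of the map in Step 1. Both edges arrive with
$dP>0$, and their slopes are as follows:
\begin{equation}\label{slopes}
\begin{aligned}
&e_1: && 0<\bar r_1\le11/\ve;\\
&e_2,\ X_0<\ve^2: && 0<\bar r_1=O_\sigma(\ve);\\
&e_2,\ X_0\ge\ve^2: && \bar r_1=\bar r_0+O_\sigma(\ve/k^2).
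\end{aligned}
\end{equation}
In all cases $r_1\le11\lambda^4/\ve$.

In Step 2 the slope satisfies
$r'=\ve(H_{PP}+2H_{qP}r+H_{qq}r^2)$. We complete the square and use
(\ref{hess}) to get
\begin{equation}\label{ric}
\ve Y^{-5}\big(1-5P^2Y^{-2}-K\sigma\big)\le r'
\le K\ve\big(Y^{-5}+Y^3r^2\big).
\end{equation}

Put $U=\sqrt{\kappa_*}+V$, which is comparable to $Y$, and put
$r^+=c\,\ve^{-1}U^{-4}$. Then $(r^+)'=4c\,\ve^{-1}U^{-5}$, while the
right side of (\ref{ric}) at $r^+$ is at most
$K(\ve+c^2\ve^{-1})U^{-5}$. So $r^+$ is a strict supersolution for a
small constant $c$ independent of $\sigma$. By (\ref{kk}),
\[
r^+(V_1)\ge\frac{c\lambda^4}{16\sigma^4\ve}>\frac{11\lambda^4}\ve .
\]
Hence $r<r^+$ down to $V=0$, and (\ref{ric}) also bounds $r$ from
below. Both edges therefore arrive at $\cA$ with $dS=dP>0$.

\smallskip

\noindent {\it Step 4. The slopes end positive.} \ The map of Step 1
has derivative close to the identity, and (\ref{ham}) is Hamiltonian.
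So the determinant of $DG$ is positive. It remains to show that
$dZ>0$ on the image of $e_2$, since the determinant then gives the
same for $e_1$.

By (\ref{form2}), (\ref{drift}), (\ref{twist}) and (\ref{ric}),
\[
r_*+\Lambda_*\frac{q_*P_*}{\kappa_*}\ \ge\ E+\ve\kappa_*^{-2}
\Big(\tfrac23\big(1+(\Lambda_*-4)\omega_*^2\big)-K\sigma\Big),
\qquad E=r_1+\Lambda_*\frac{q_1P_*}{\kappa_*}.
\]
Here $1+(\Lambda_*-4)\omega_*^2\ge\Lambda_*-3\ge\eta/2$. So it is
enough to prove $E\ge-\sigma\ve\kappa_*^{-2}$.

{\it Case 1: $X_0<\ve^2$.} \ Here $r_1>0$, and (\ref{kk}) gives
\[
\Big|\frac{q_1P_*}{\kappa_*}\Big|
\le2(\lambda\sqrt{\kappa_*})^3\kappa_*^{-2}\le K\ve^2\kappa_*^{-2}.
\]

{\it Case 2: $X_0\ge\ve^2$.} \ Here $\ve\ll k$, so $\kappa_*$ and
$\kappa_0$ are comparable. We have
\[
E=\lambda^4\Big(\bar r_1+\Lambda_*\bar q_1
\frac{\bar P_*}{e+\bar P_*^2}\Big).
\]
Now $|\bar P_*-\bar P_0|\le\ve$, and between these two values the
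derivative of $\bar P/(e+\bar P^2)$ is at most $2/k^2$ in modulus.
Also $\bar q_1=1+O_\sigma(\ve)$ and $\Lambda_*=\Lambda_0+O(\ve)$. So
the second term in the bracket is $-\bar r_0+O_\sigma(\ve/k^2)$. By
(\ref{slopes}),
\[
E=O_\sigma(\ve\lambda^4k^{-2})=O_\sigma(\ve k^2\kappa_*^{-2}).
\]
This suffices, since $k^3\le\delta\ll\sigma$. \epf

\noindent {\bf C. The return map $T$.} \ By reversibility, the points
of $\cA$ whose forward orbits next meet the sections in $\Sigma_\pm$
form the open sets $\cA_\pm=\cR G(\Sigma_\pm)$. Let
$\cW=\cA\setminus(\cA_+\cup\cA_-)$. By Lemma \ref{miss}, $\cW$ lies in
the stable manifold of the south pole, so it has zero area. The first
return map to $\cA$ is
\[
T=G\circ\cR\circ G^{-1}\circ\cR:\ \cA_+\cup\cA_-\to\cA .
\]
It preserves the flux of $u$ through $\cA$. This is a finite measure
$\mu\,dZ\,dS$ with a continuous density $\mu>0$. For $\bp\in\cA_+$ we
call $\cR G^{-1}\cR\,\bp\in\Sigma_+$ the \emph{landing point} of $\bp$.

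\begin{prop}\label{cone}
$DT$ is positive everywhere on $\cA_+\cup\cA_-$. Put
$Q=\mu\,dZ\,dS$, regarded as a quadratic form. On the cone
$\{dZ\ge0,\ dS\ge0\}$ we have $Q\circ DT\ge\theta Q$, where $\theta$ is
a continuous function on $\cA_+\cup\cA_-$ with $\theta>1$.
\end{prop}
\pf If a matrix $M$ is positive, then so is
${\rm diag}(1,-1)\,M^{-1}\,{\rm diag}(1,-1)$. So $DT=(t_{ij})$ is
positive by Propositions \ref{far} and \ref{near}. Invariance of the
flux means that $(\mu\circ T)\det DT=\mu$. We may therefore take
\[
\theta=\frac{t_{11}t_{22}+t_{12}t_{21}}{t_{11}t_{22}-t_{12}t_{21}}.
\]
\epf

\section{Dynamics of the Heteroclinic Tangle}\label{s4}

For $\bp\in\cA$ and $n\ge0$, let $c_n(\bp)=\pm1$ if
$T^n\bp\in\cA_\pm$. Let $c_n(\bp)=0$ if $T^n\bp$ lies in $\cW$ or is
undefined. We call $(c_n)_{n\ge0}$ the \emph{code} of $\bp$, and we put
\[
\xi^+(\bp)=\sum_{n\ge0}c_n(\bp)\,2^{-n-1},\qquad
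\xi^-(\bp)=\xi^+(\cR\bp),\qquad \Xi=(\xi^+,\xi^-).
\]
Thus $\xi^+$ records the future climbs and $\xi^-$ the past ones. On
$\cA_+\cup\cA_-$,
\begin{equation}\label{baker}
\xi^+\circ T=2\xi^+-c_0,\qquad \xi^-\circ T=\tfrac12(\xi^-+c_0).
\end{equation}

\subsection{The return map near its singularities}

\begin{lemma}\label{where}
Every point of $\cW$ other than the origin has $Xs<0$. Moreover, the
set $\{X\ge0,\ s\ge0\}\setminus\{0\}$ lies in $\cA_+$.
\end{lemma}
\pf Along an orbit starting in $\cW$ we have $y<0$ and $|X|<2\delta$
for $t>0$. Where $|y|\le\ve$ and $|X|<2\delta$ we have
$|\dot y|\ge\frac12$. It follows that $y<-\ve/2$ for $t\ge1$, since
otherwise $y$ would vanish at a positive time.

Write $(x,z)=R(\sin\vartheta,\cos\vartheta)$. Then
\[
\dot\vartheta=\ve+2|y|\sin2\vartheta,\qquad
\dot R=|y|\,(3\sin^2\vartheta-\cos^2\vartheta)\,R .
\]
Suppose that initially $R>0$ and $\vartheta\in[0,\pi/2]$. While
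$\vartheta\in[0,\pi/2]$ it increases at rate at least $\ve$. It cannot
reach $3\pi/4$ before $t=1$, because $\dot\vartheta\le\ve$ on
$[\pi/2,3\pi/4]$. It cannot do so later, because then
$\dot\vartheta<0$ at $3\pi/4$. So eventually
$\vartheta\in[\pi/4,3\pi/4]$, and $R$ increases. This contradicts
convergence to the pole. With the symmetry $\cS$, the first claim
follows.

The set in the second claim is connected and misses $\cW$. It meets
$\cA_+$ by (\ref{polar}), so it lies in $\cA_+$. \epf

\begin{lemma}\label{edge}
The following statements hold, together with their images under $\cS$.

(a) If $\bp_j\in\cA_+$ converge to a point of $\cW$, then
$s(T\bp_j)\to-\infty$, and $X(T\bp_j)<0$ for large $j$.

(b) If $X(\bp)\ge0$ and $s(\bp)\ge1$, then $\bp\in\cA_+$,
$X(T\bp)>0$ and $s(T\bp)\ge s(\bp)-\frac12$.

(c) If $X(\bp)\ge\frac12X_m$, then $\bp\in\cA_+$, $X(T\bp)>0$ and
$|\ln a(T\bp)-\ln a(\bp)|\le K\ve$.

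(d) No point has $c_n=+1$ for all $n\ge0$.
\end{lemma}
\pf Let $\br$ be the landing point of $\bp$. Then $G(\br)=T\bp$ and
$G(\cR\br)=\cR\bp$. So (\ref{farest}) and (\ref{nearest}) describe both
halves of the return.

(a) The landing points $\br_j$ have no accumulation point in
$\Sigma_+$, for otherwise $\lim\bp_j\in\cA_+$. By (\ref{farest}) we
must have $X(\br_j)<\delta$ for large $j$. Then $\lambda_j\to0$, since
$X(\br_j)=\lambda_j^3\kappa(\br_j)^{3/2}$. By (\ref{nearest}), $P$
drops by an amount between $\ve/(4\lambda_j)$ and $\ve/\lambda_j$ in
each half. Hence $P(T\bp_j)\to-\infty$ and
$X(\br_j)^{1/3}\le\ve+o(1)$. The second estimate in (\ref{nearest})
now gives $X(T\bp_j)<0$.

(b) By Lemma \ref{where}, $\bp\in\cA_+$. If $X(\br)\ge\delta$, use
(\ref{farest}). Otherwise (\ref{nearest}) gives
$X(\br)\ge\ve(\frac23\tanh1-\frac1{10})>\ve/3$. Then
$\ve/\lambda\le2\ve^{2/3}\sqrt{\kappa(\br)}$, so $s$ changes by
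$O(\ve^{2/3})$ in each half. A second use of (\ref{nearest}) gives
$X(T\bp)>0$.

(c) This follows from (\ref{polar}).

(d) Suppose that all landing points are in $\Sigma_+$. Each half of a
return lowers $s$ by at least $\ve/K$. This follows from
(\ref{farest}), or from (\ref{nearest}) and
$1/\lambda\ge\sqrt{\kappa(\br)}$. So eventually $\omega\le-\frac12$ at
every crossing. From then on, by the same two estimates, each half
multiplies $X_m-X$ by at least $1+\ve/K$. This is impossible, since
$X_m-X<2X_m$. \epf

By (d), no code ends in a constant nonzero tail. So $|\xi^\pm|<1$ and
$c_0={\rm sgn}\,\xi^+$. By (\ref{baker}), $\xi^+$ determines the code.

\begin{lemma}\label{proper}
The map $\Xi:\cA\to(-1,1)^2$ is continuous and proper.
\end{lemma}
\pf At a point whose code has no zero, each $c_n$ is locally constant,
so $\xi^+$ is continuous there. At any other point, (\ref{baker})
reduces the question to continuity at points of $\cW$. By Lemma
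\ref{edge}(a),(b), points of $\cA_+$ close to a point of $\cW$ have
codes beginning $+1,-1,\dots,-1$, with as long a run as we wish. So
$\xi^+$ tends to $0$. The same holds in $\cA_-$.

Let $\bp_j$ leave every compact set. Along a subsequence, $a\to0$ or
$|s|\to\infty$. In the first case $|\xi^+|\to1$ by Lemma
\ref{edge}(c). In the second, after applying $\cS$ and $\cR$, we may
assume $X\ge0$ and $s\to+\infty$. Then $\xi^+\to1$ by Lemma
\ref{edge}(b). \epf

\subsection{The tangle as a single horseshoe}
Write $\bp\le\bp'$ if $Z(\bp)\le Z(\bp')$ and $S(\bp)\le S(\bp')$.
Write $\bp<\bp'$ if both inequalities are strict.

\begin{lemma}\label{order}
Let $\bp\le\bp'$ be distinct points with the same code. Then both lie
in $\cW$, and $\bp<\bp'$ does not hold.
\end{lemma}
\pf {\it Step 1. Monotonicity.} \ Follow a straight segment, in the
coordinates $(Z,S)$, on which $dZ\ge0$ and $dS\ge0$. While it is in
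$\cA_+$, the function $S\circ T$ increases along it. By Lemma
\ref{edge}(a), the segment cannot then reach $\cW$. So once it is in
$\cA_+$ it stays there. By the symmetry $\cS$, a point of $\cA_-$ is
preceded only by points of $\cA_-$.

Thus $c_0$ is nondecreasing for our order. If two distinct ordered
points have the same $c_0\ne0$, the segment between them lies in
$\cA_{c_0}$, and their images are strictly ordered. By induction, any
point between two ordered points with the same code has that code too.

\smallskip

\noindent {\it Step 2. No open set has a single code.} \ Suppose an
open set $O$ does. By Poincar\'e recurrence, almost every point of $O$
returns to $O$ infinitely often. So the code is periodic and has no
zero, and it is not constant by Lemma \ref{edge}(d). For all large $n$,
the sets $\Xi(T^nO)$ then lie in one compact subset of
$\{\xi^+\ne0\}\subset(-1,1)^2$. By Lemma \ref{proper}, the sets $T^nO$
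lie in one compact subset of $\cA_+\cup\cA_-$.

Take a segment in $O$ with $dZ,dS>0$. Its images are increasing curves
in this compact set, so their lengths are bounded. But by Proposition
\ref{cone}, $Q$ grows exponentially and uniformly on their tangent
vectors. This is a contradiction.

\smallskip

\noindent {\it Step 3.} \ If $\bp<\bp'$, the open rectangle between
them contradicts Step 2. If $c_0\ne0$, then $T\bp<T\bp'$, and the same
contradiction arises. \epf

\begin{theorem}[{\bf One horseshoe}]\label{th1}
There is $\ve_0>0$ such that, for $0<|\ve|<\ve_0$, the map $\Xi$ is a
homeomorphism from $\cA$ onto $(-1,1)^2$. It conjugates $T$ to the
baker's map
\[
(\xi^+,\xi^-)\mapsto\big(2\xi^+-{\rm sgn}\,\xi^+,\
\tfrac12(\xi^-+{\rm sgn}\,\xi^+)\big),\qquad \xi^+\ne0 .
\]
Every streamline in $B$ other than the two chords meets $\cA$.
\end{theorem}
\pf Suppose that $\Xi(\bp)=\Xi(\bp')$ and $\bp\ne\bp'$. Then $\bp$ and
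$\bp'$ have the same code, and so do $\cR\bp$ and $\cR\bp'$. Recall
that $\cR(Z,S)=(Z,-S)$.

If the two points differ in both coordinates, one of these pairs is
strictly ordered. This contradicts Lemma \ref{order}. If they share a
coordinate, both pairs are ordered. Lemma \ref{order} then puts $\bp$
and $\bp'$ in $\cW\cap\cR\cW$, which contains only the origin by Lemma
\ref{where}. So $\Xi$ is injective.

By invariance of domain, its image is open. By Lemma \ref{proper}, its
image is closed in $(-1,1)^2$. So $\Xi$ is a homeomorphism onto the
square. The conjugacy is (\ref{baker}). The last statement follows
from Lemma \ref{miss}, since $G$ is defined on all of $\Sigma$. \epf

\noindent {\bf Remarks:} \ 1. The points with $\xi^+$ and $\xi^-$ both
non-dyadic are those whose streamlines return to $\cA$ infinitely often
in both directions. They correspond one-to-one to the two-sided
sequences with infinitely many changes of sign in both directions. All
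other streamlines through $\cA$ begin or end at a pole.

2. By Lemma \ref{edge}(c), a streamline that comes within a small
distance $a$ of a chord winds around it at least
$(K\ve)^{-1}\ln(1/a)$ times before changing cells. The map from one
change of cell to the next is thus infinitely wrapped, with a
logarithmic singularity, like the maps of \cite{WO}. Modulo $\cS$, and
on the set of Remark 1, it is the full shift whose infinitely many
symbols are the numbers of turns.

\subsection{Hyperbolicity and ergodicity}
To apply Pesin's theory, cut off a vector potential of $u$ outside a
larger ball. This gives a smooth volume-preserving flow on a
three-torus, with $B$ as an invariant set.

\begin{theorem}[{\bf Hyperbolicity}]\label{th2}
Let $0<|\ve|<\ve_0$. For each $n\geq1$ the map $T^n$ has exactly
$2^n-2$ fixed points, and every closed streamline in $B$ is hyperbolic.
At almost every point of $B$ the Lyapunov exponents are $\chi_+>0$, $0$
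and $-\chi_+$.
\end{theorem}
\pf The count follows from Theorem \ref{th1}. At a fixed point of
$T^n$, the matrix $DT^n$ has positive entries and determinant $1$. So
its trace exceeds $2$.

By Theorem \ref{th1}, and since $\cW$ has zero area, almost every orbit
meets $\cA_+\cup\cA_-$. Apply Birkhoff's theorem to flow boxes over an
exhaustion of $\cA_+\cup\cA_-$ by compact sets. Almost every orbit
crosses one of these compact sets $C$ with positive frequency in time.

By Proposition \ref{cone}, $Q$ never decreases on the cone, and it is
multiplied by at least $\min_C\theta>1$ at each crossing of $C$. On
$C$, the form $Q$ is bounded by a multiple of the squared norm. So the
top exponent is positive. The exponent along the flow is zero, and the
three exponents have sum zero. \epf

\begin{theorem}[{\bf Ergodicity}]\label{th3}
For $0<|\ve|<\ve_0$, the flow of (\ref{eq}) in $B$ is ergodic with
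respect to volume. Its metric entropy is $\chi_+>0$.
\end{theorem}
\pf We use the stable manifold theorem and the absolute continuity
theorem of \cite{P}; see also \cite{BP}. After sliding the local
manifolds along the flow into $\cA$, they give the following. There
are compact sets $L_j\subset\cA$, whose union has full measure, and
$C^1$ arcs $\gamma^s(\bp),\gamma^u(\bp)\subset\cA$ through each
$\bp\in L_j$, with these properties.

(P1) On $L_j$ the arcs have size bounded below, and they depend
continuously on $\bp$ in the $C^1$ topology. At $\bp$ they are tangent
to the stable and the unstable direction. Up to a shift of time, the
orbits through $\gamma^s(\bp)$ are forward asymptotic to that of $\bp$,
and those through $\gamma^u(\bp)$ are backward asymptotic to it.

(P2) A null subset of $\cA$ meets $\gamma^u(\bp)$ in a set of zero
length, for almost every $\bp$.

(P3) Let $E\subset L_j$ have positive measure, and let a $C^1$ arc
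cross every $\gamma^s(\bp)$, $\bp\in E$, transversally. Then the
crossing points form a set of positive length.

\smallskip

\noindent {\it Step 1. Stable arcs and codes.} \ A nonzero vector with
$dZ\,dS\ge0$ enters the open cone, up to sign, after one iterate. It
then grows as in the proof of Theorem \ref{th2}. So the stable
direction has $dZ\,dS<0$. By reversibility, the unstable direction has
$dZ\,dS>0$. We shorten the arcs so that these inequalities hold along
them.

For almost every $\bp$, all points of $\gamma^s(\bp)$ return to $\cA$
infinitely often, by (P1). Each $c_n$ is then locally constant on
$\gamma^s(\bp)$, so the whole arc has the code of $\bp$.

Conversely, let $\bp$ return infinitely often to $L_j$, and let $\br$
have the same code as $\bp$. By (\ref{baker}), the distance between
$\Xi(T^n\br)$ and $\Xi(T^n\bp)$ tends to $0$. By Theorem \ref{th1},
$T^n\br$ is as close as we wish to $T^n\bp$ at late returns to $L_j$.
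The level line of $S$ through $T^n\br$ then meets $\gamma^s(T^n\bp)$ at
an interior point. That point has the same code as $T^n\br$, so it
equals $T^n\br$ by Lemma \ref{order}. Hence
$T^n\br\in\gamma^s(T^n\bp)$. The same holds for unstable arcs in
backward time.

\smallskip

\noindent {\it Step 2. Hopf's argument.} \ Let $\varphi$ be continuous
on $\overline B$, and let $\varphi^\pm$ be its forward and backward
time averages. They agree almost everywhere and are constant along
orbits. Also, $\varphi^+$ is constant on stable arcs and $\varphi^-$ on
unstable arcs.

Let $\bp$ and $\bp'$ be typical points. By this we mean that Step 1
applies to them, and that all of their iterates $\bp''$ have two
further properties, which hold almost everywhere. First,
$\varphi^+=\varphi^+(\bp'')$ almost everywhere on $\gamma^u(\bp'')$;
this follows from (P2). Second, whenever $\bp''\in L_j$ and $d>0$, the
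point $\bp''$ is in the support of the measure restricted to
$L_j\cap\{|\varphi^+-\varphi^+(\bp'')|<d\}$.

By Theorem \ref{th1} there is a point $\br$ with
$\xi^-(\br)=\xi^-(\bp)$ and $\xi^+(\br)=\xi^+(\bp')$. By Step 1, for
suitable $n$ and $n'$, the point $T^{-n}\br$ is interior to
$\gamma^u(T^{-n}\bp)$, and $T^{n'}\br$ is interior to
$\gamma^s(T^{n'}\bp')$.

A short piece of the first arc is mapped by $T^{n+n'}$ to an arc
$\gamma$ through $T^{n'}\br$ with $dZ\,dS>0$. So $\gamma$ crosses
$\gamma^s(T^{n'}\bp')$ transversally. By (P1), it also crosses the
stable arcs of all nearby points of the same set $L_j$.

By (P3), for every $d>0$ we have $|\varphi^+-\varphi^+(\bp')|<d$ on a
subset of $\gamma$ of positive length. But $\varphi^+=\varphi^+(\bp)$
almost everywhere on $\gamma$. So $\varphi^+(\bp)=\varphi^+(\bp')$.

Thus $\varphi^+$ is almost everywhere constant on $\cA$, and hence on
$B$. The flow is ergodic. By Pesin's entropy formula \cite{P}, its
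entropy is $\chi_+$. \epf

\noindent {\bf Remarks:} \ 1. We have not computed $\ve_0$, and we make
no claim about mixing of the flow or its rate.

2. The boundary condition is that of a drop: $u$ is tangent to the
sphere but does not vanish on it.

3. The invariant chords are essential for (\ref{polar}). They are the
reason for choosing $\gamma=1$ in (\ref{fam}). Our proof does not
apply to the stretch--twist--fold value $\gamma=2/3$.

\appendix

\section{Proof of Lemma \ref{convex}}

On the unperturbed curve we have $y=\sqrt{1-\rho^2-X^2\rho^{-6}}$ and
$d\rho=y\rho\,dt$. So
\[
F(X)=\int y\rho\,d\rho=\iint_{\{x\rho^3\ge X\}}\rho\,d\rho\,dy ,
\]
where $y,\rho>0$ and $x=\sqrt{1-\rho^2-y^2}$. This gives $F(X_m)=0$,
$F'=-m$ and $F(0)=\frac13$. Dirichlet's integral gives, for $j\ge0$,
\[
M(j):=\int_0^{X_m}X^{2j}m\,dX=\iint(\rho^6x^2)^j\rho\,d\rho\,dy
=\frac{\sqrt\pi}4\,\frac{\Gamma(3j+1)\,\Gamma(j+1)}{\Gamma(4j+\frac52)} .
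\]
Since $X_m^2=27/256$, Gauss's multiplication formula turns this into
\[
(2j+1)X_m^{-2j}M(j)=c\prod_{i=1}^5\frac{\Gamma(j+a_i)}{\Gamma(j+b_i)},
\]
where $c>0$ is a constant and
\[
(a_i)=\big(\tfrac13,\tfrac23,1,1,\tfrac32\big),\qquad
(b_i)=\big(\tfrac12,\tfrac58,\tfrac78,\tfrac98,\tfrac{11}8\big).
\]

We now use a majorization argument of the kind found in Alzer
\cite{Al}. The partial sums of $(a_i)$ are $\frac13,1,2,3,\frac92$.
Those of $(b_i)$ are $\frac12,\frac98,2,\frac{25}8,\frac92$. So
$(a_i)$ majorizes $(b_i)$. By Karamata's inequality,
\[
l(t)=\frac{\sum_ie^{-a_it}-\sum_ie^{-b_it}}{t\,(1-e^{-t})}>0
\qquad(t>0).
\]
The function $l$ decays exponentially. It extends continuously to
$t=0$, with $l(0)=\frac12(\sum a_i^2-\sum b_i^2)>0$. We have
\[
\ln\prod_{i=1}^5\frac{\Gamma(j+a_i)}{\Gamma(j+b_i)}
=\int_0^\infty e^{-jt}\,l(t)\,dt .
\]
Indeed, both sides have the same second derivative in $j$. Both tend
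to $0$ as $j\to\infty$, the left side by Stirling's formula.

Let $l_*=\sum_{n\ge1}l^{*n}/n!$, where $l^{*n}$ is the $n$-fold
convolution. Then $l_*$ is continuous, bounded and integrable, and
$l_*\ge l>0$. Exponentiating gives
\[
(2j+1)X_m^{-2j}M(j)=c\Big(1+\int_0^\infty e^{-jt}\,l_*(t)\,dt\Big).
\]
By Fubini's theorem, the function
\[
\hat m(X)=\frac c{X_m}+2c\int_X^{X_m}
l_*\big(2\ln(X_m/v)\big)\,\frac{dv}{v^2}
\]
has the same moments $M(j)$ as $m$. Polynomials in $X^2$ are dense in
$C[0,X_m]$, so $m=\hat m$. Therefore
\[
X^2F''(X)=-X^2m'(X)=2c\,l_*\big(2\ln(X_m/X)\big).
\]
This is continuous, positive and bounded on $(0,X_m]$. Finally, $m$ is
positive and decreasing, so $Xm(X)\le F(0)$. \epf

\end{document}
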